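\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Wu}{W^{\mathrm u}}
\newcommand{\Ws}{W^{\mathrm s}}
\newcommand{\Wss}{W^{\mathrm{ss}}}
\newcommand{\Euu}{E^{\mathrm{uu}}}

\title[Cycles of arbitrary coindex]{Heterodimensional cycles of arbitrary coindex: robust cycles and robust tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study heterodimensional cycles in any dimension and of any coindex. If the cycle contains a heterodimensional tangency then, for every $1\le r\le\infty$, a $C^r$ small perturbation places whichever of the two saddles one chooses in a robust cycle, and relates it to a basic set with a robust homoclinic tangency. Nothing is assumed about the multipliers, the transitions or the type of the tangency. An example shows that the two saddles cannot always be kept in the same robust cycle. In the $C^1$ topology no tangency is needed to get robust cycles: every heterodimensional cycle is approximated by robust ones.
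\end{abstract}

\maketitle

\section{Introduction}

According to a conjecture of Palis \cite{Pa}, hyperbolicity can only fail robustly near homoclinic tangencies or heterodimensional cycles. Both configurations are easily destroyed when they are associated to periodic orbits, and Bonatti \cite{Bo} proposed to replace them by their robust versions. To compare the two conjectures one has to know whether every cycle generates a robust one.

The \emph{index} of a transitive hyperbolic set is the dimension of its unstable bundle. Two such sets $\Sigma,\Upsilon$ with different indices form a \emph{(heterodimensional) cycle} if $\Wu(\Sigma)$ meets $\Ws(\Upsilon)$ and $\Wu(\Upsilon)$ meets $\Ws(\Sigma)$. The difference of the indices is the \emph{coindex}. A cycle, or a homoclinic tangency of a hyperbolic set, is \emph{$C^r$ robust} if the continuations of the sets have one for all $C^r$ close diffeomorphisms.

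Consider a cycle associated to the orbits of two saddles $P$ and $Q$, where $P$ has the larger index. It can be \emph{$C^r$ stabilised} if arbitrarily $C^r$ small perturbations give $C^r$ robust cycles between transitive hyperbolic sets containing the continuations of $P$ and $Q$. It is \emph{nontransverse} if the unstable manifold of the orbit of $P$ and the stable manifold of the orbit of $Q$ have a nontransverse intersection, called a \emph{heterodimensional tangency}.

Cycles of coindex one are well understood. Bonatti and D\'iaz \cite{BD08} proved that they are $C^1$ approximated by robust cycles. Their $C^1$ stabilisation is studied in \cite{BDK}, and it may fail \cite{BD12}. For $r\ge2$, D\'iaz and P\'erez \cite{DP} stabilised a class of three-dimensional nontransverse cycles between saddle-foci, defined by a spectral inequality and conditions on the transitions. For a subclass with elliptic tangencies they also obtained robust homoclinic tangencies. Later, Li and Turaev \cite{LT} showed that every coindex one cycle is $C^r$ approximated by robust cycles, and that it can be stabilised if a central multiplier is nonreal. In the latter case Li \cite{Li} obtained $C^1$ robust tangencies.

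In higher coindex, orbits may leave the cycle along central directions and never return. The closest result we know is due to Barrientos, D\'iaz, Ki, Lizana and P\'erez \cite{BDKLP}. They consider partially hyperbolic cycles of coindex two with four additional heteroclinic orbits lying on strong invariant manifolds, and obtain robust cycles of coindices one and two by $C^1$ perturbations. Here we allow any coindex and assume no such additional orbits.

\subsection{Robust cycles and robust tangencies: precise statements}
Throughout, $M$ is a closed manifold of dimension $d\ge3$.

\begin{theorem}\label{t.main}
Let $1\le r\le\infty$ and let $f\in\mathrm{Diff}^r(M)$ have a nontransverse cycle, of any coindex, associated to saddles $P$ and $Q$. Choose $S\in\{P,Q\}$. Then there are $C^\infty$ diffeomorphisms $g$ arbitrarily $C^r$ close to $f$ such that:
\begin{itemize}
\item[(i)] the continuation $S_g$ belongs to a basic set having a $C^1$ robust cycle of coindex one with another basic set;
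\item[(ii)] $S_g$ is homoclinically related to a basic set with a $C^2$ robust homoclinic tangency.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t.all}
Every $f\in\mathrm{Diff}^1(M)$ with a heterodimensional cycle associated to saddles $P$ and $Q$ is $C^1$ approximated by diffeomorphisms with $C^1$ robust cycles of coindex one. If the initial coindex is at least two, one of the basic sets in the robust cycle can be chosen to contain the continuation of $P$ or of $Q$.
\end{theorem}

In \cite{DP} both saddles take part in the robust cycle. This cannot be asked for in the generality of Theorem~\ref{t.main}.

\begin{theorem}\label{t.fragile}
For every $d\ge3$ there is a $C^\infty$ diffeomorphism of $\mathbb S^1\times\mathbb S^{d-1}$ with a nontransverse cycle of coindex $d-2$ that cannot be $C^r$ stabilised for any $1\le r\le\infty$.
\end{theorem}

In particular, the answer to \cite[Question 2]{BP} is negative in general. The example is a nontransverse relative of the fragile cycles of \cite{BD12}.

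\begin{remark}
We do not prove the $C^r$ version of Theorem~\ref{t.all} for $r\ge2$. Besides nontransverse cycles, our $C^r$ arguments cover only the cycles in Corollary~\ref{c.strong}. For the remaining ones we use two $C^1$ tools, the connecting lemma and Lemma~\ref{l.franks}. We make no claim about robust cycles of coindex larger than one.
\end{remark}

\subsection{Our approach: a renormalisation along the heteroclinic set}
Let $c$ be the coindex. We work with the whole set $\cN=\Wu(P)\cap\Ws(Q)$. A point of $\cN$ has a coordinate $y\in\R^c$ recording how its orbit leaves $P$, and a coordinate $\beta$ in $\R$ or $\C$ recording how it approaches $Q$ along the weakest stable direction. Along suitable unfoldings, the return maps converge to the relation
\[
y(\bar p)=a+L(\kappa\beta(p)),\qquad p,\bar p\in\cN,
\]
where $L$ is linear and $a,\kappa$ are free parameters. The manifold $\Wu(Q)$ appears as the set $\{y=a\}$.

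Suppose that $\beta(p)=\beta(q)$ and choose the parameters so that $a=y(q)$ and $p$ is fixed by the relation. Then $\Wu(Q)$ goes through $q$ and afterwards lands on $p$. If $p$ has one expanding direction, this yields a cycle of coindex one, to which \cite{LT} applies. A tangency provides such pairs $p,q$ locally. Without tangencies we find them by invariance of domain, unless $\cN$ meets or accumulates on a strong invariant manifold.

\subsection*{Organisation of the paper}
Sections~\ref{s.setting} and~\ref{s.pert} describe the setting and the perturbations. The renormalisation is in Section~\ref{s.ren}, and the criterion for coindex one cycles in Section~\ref{s.crit}. Theorem~\ref{t.main} is proved in Sections~\ref{s.cycles} and~\ref{s.tang}, Theorem~\ref{t.all} in Section~\ref{s.all}, and Theorem~\ref{t.fragile} in Section~\ref{s.fragile}.

\section{The bifurcation setting}\label{s.setting}

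Perturbations are always arbitrarily small. After making one we keep the names of the diffeomorphism and of its saddles.

\subsection{Three known results}

\begin{theorem}[{\cite[Theorem C and the paragraph following it]{LT}}]\label{t.LT}
Suppose that a $C^\infty$ diffeomorphism has a coindex one cycle associated to two saddles, one of which has a transverse homoclinic point. Then it is a $C^\infty$ limit of diffeomorphisms with a $C^1$ robust cycle between basic sets containing the continuations of the two saddles.
\end{theorem}

\begin{theorem}[{\cite{Ne,GTS,PV,Ro}; for this form see \cite[Section 1.3]{Li}}]\label{t.N}
A $C^\infty$ diffeomorphism with a homoclinic tangency associated to a saddle is a $C^\infty$ limit of diffeomorphisms for which the continuation of the saddle is homoclinically related to a basic set with a $C^2$ robust homoclinic tangency.
\end{theorem}

\begin{theorem}[Connecting lemma, \cite{Ha,WX}]\label{t.H}
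Let $Z$ be a nonperiodic point of $f$ and $\mathcal U$ a $C^1$ neighbourhood of $f$. There is $n_*$ such that every small ball $V$ centred at $Z$ contains a ball $V'$ centred at $Z$ with the following property. Let $Z_1,Z_2$ lie outside the tube $\bigcup_{i=1}^{n_*}f^{-i}(V)$, and suppose that the forward orbit of $Z_1$ and the backward orbit of $Z_2$ meet $V'$. Then $Z_2$ is in the forward orbit of $Z_1$ for some $g\in\mathcal U$ equal to $f$ outside the tube.
\end{theorem}

\subsection{Prepared cycles}
Let $Q$ have index $u$ and $P$ index $u+c$, and put $s=d-u-c$. Choose $P,Q$ in their orbits so that
\[
\cN=\Wu(P)\cap\Ws(Q)
\]
is nonempty, and contains a tangency if the cycle is nontransverse. Fix $X\in\Wu(Q)$ and $n_0\ge1$ with $\widetilde X=f^{n_0}(X)\in\Ws(P)$. Let $F=f^\ell$, where $\ell$ is twice the product of the periods. We say that $f$ is \emph{prepared} if it satisfies (A)--(C) below.

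\medskip\noindent\textbf{(A)} \emph{Linear local dynamics.} The map $f$ is $C^\infty$. The multipliers of each saddle are simple, and two of them have the same modulus only if they are conjugate. The first return maps at $P$ and $Q$ are $C^\infty$ linearisable.

In the linearising coordinates we write
\begin{align*}
F(w,x)&=(Aw,\Gamma x),& (w,x)&\in\R^s\times\R^{c+u},&&\text{near }P,\\
F(z,v)&=(\Lambda z,Bv),& (z,v)&\in\R^{s+c}\times\R^{u},&&\text{near }Q,
\end{align*}
where $A,\Lambda$ contract and $\Gamma,B$ expand. We take $\Gamma=\Omega G=G\Omega$, where $G$ is diagonal with entries $1<g_1\le\dots\le g_{c+u}$ and $\Omega$ rotates the planes of the nonreal multipliers by angles $2\pi\theta_1,\dots,2\pi\theta_l$. Put $\gamma=g_c$ and split
\[
x=(x',x'')\in\R^c\times\R^u,\qquad G=G'\oplus G''.
\]
Let $E\subset\R^c$ be the eigenspace of $G'$ for $\gamma$, and $\Pi\colon\R^c\to E$ the coordinate projection. The dimension of $E$ is one or two.

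Identify the weakest stable space of $Q$ with $\K=\R$ or $\C$, according to its dimension. Let $\beta(z)\in\K$ be the spectral projection onto it, so that $\beta(\Lambda z)=\lambda\beta(z)$ for some $\lambda\in\K$. The strong stable manifold $\Wss(Q)\subset\Ws(Q)$ is given by $\beta=0$. Put $\K^+=(0,\infty)$ if $\K=\R$ and $\K^+=\C\setminus\{0\}$ if $\K=\C$. Write $\lambda=|\lambda|e^{2\pi i\theta_0}$ and $\vartheta=\log\gamma/\log|\lambda|^{-1}$.

\medskip\noindent\textbf{(B)} \emph{Arithmetic condition.} The numbers $1,\vartheta,\theta_1,\dots,\theta_l$, together with $\vartheta\theta_0$ if $\K=\C$, are rationally independent.

\medskip
By iteration, the coordinates $(w,x)$ extend to a neighbourhood of any compact disc of $\Wu(P)$ or of $\Ws(P)$. The same holds for $(z,v)$ and $Q$. So both systems are defined near each point of $\cN$, where the branches of $\Wu(P)$ and $\Ws(Q)$ are $\{w=0\}$ and $\{v=0\}$. The map $p\mapsto(x(p),z(p))$ identifies $\cN$ with a closed subset of $\R^{c+u}\times\R^{s+c}$. We give $\cN$ this topology.

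\medskip\noindent\textbf{(C)} \emph{Generic transition.} The block $\partial x''/\partial v$ of the derivative at $X$ of $f^{n_0}\colon(z,v)\mapsto(w,x)$ is invertible. Thus near $X$ this map is given by
\begin{equation}\label{e.trans}
v=V(z,x''),\qquad w=W(z,x''),\qquad x'=h(z,x''),
\end{equation}
where $h(z,x'')=h_1z+h_2x''+O(|z|^2+|x''|^2)$. Moreover, the real linear map
\[
L=\Pi\circ h_1|_{\K}\colon\K\to E
\]
has maximal rank.

\begin{lemma}\label{l.prep}
Every $f\in\mathrm{Diff}^r(M)$ with a cycle is a $C^r$ limit of prepared diffeomorphisms. A heterodimensional tangency can be preserved in this process. So can an intersection of $\Wu(P)$ with $\Wss(Q)$, if the multipliers of $Q$ are already as in \textup{(A)}.
\end{lemma}

\begin{proof}
Smooth $f$ and perturb the multipliers so that they are nonresonant and as in (A) and (B). Almost every choice has these properties, and Sternberg's theorem gives the linearisations. Small discs of the invariant manifolds through $X$, and through the relevant point of $\cN$, have moved slightly in the $C^1$ topology. We restore their intersections, and the tangency, by composing with diffeomorphisms close to the identity that are supported in fixed small balls and affine near the centres. One more perturbation of this kind at $\widetilde X$ gives (C).
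\end{proof}

Since $g_i\le\gamma\le g_j$ for $i\le c<j$, the limit $K=\lim_m (G')^mh_2(G'')^{-m}$ exists and takes values in $E$. Define
\[
y=x'-Kx''\in\R^c.
\]
Near a point where $\Wu(P)$ and $\Ws(Q)$ are transverse, $\cN$ is a manifold of dimension $c$. We write $dy_p$ and $d\beta_p$ for the differentials restricted to $T_p\cN$. A point $p\in\cN$ is \emph{regular} if $(w,y,v)$ are local coordinates of $M$ at $p$. Equivalently, $p$ is transverse and $dy_p$ is invertible.

\section{Perturbations along heteroclinic orbits}\label{s.pert}

Let $f$ be prepared and $p\in\cN$. The perturbations below are supported in small balls around points of the orbit of $p$. They keep $f$ prepared and do not change $\Gamma,\Lambda,K,L$. They also do not change the coordinates near finitely many given points of $\cN$ on other orbits.

\begin{lemma}\label{l.jet}
On a small fixed neighbourhood of $(0,x(p))$, the change of coordinates $(w,x)\mapsto(z,v)$ can be replaced by any sufficiently $C^\infty$ close map, by means of a $C^\infty$ perturbation of $f$.
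\end{lemma}

\begin{proof}
Let $\phi$ be a diffeomorphism supported in a small ball around $p$. On passing from $f$ to $\phi\circ f$, the coordinates $(z,v)$ near $p$ are unchanged, while $(w,x)$ becomes $(w,x)\circ\phi^{-1}$. Choose $\phi$ by cutting off the required change.
\end{proof}

In particular, $p$ can be made regular without changing $x(p)$ and $z(p)$. Once it is regular, $y(p)$, $\beta(p)$ and $d\beta_p$ can be varied slightly and independently. The next lemma is an instance of Franks' lemma \cite{Fr}.

\begin{lemma}\label{l.franks}
Let $p$ be regular and let $H$ be an orientation preserving real linear automorphism of $\K$. There is a smooth, $C^1$ small perturbation that replaces $d\beta_p$ by $H\,d\beta_p$ and changes neither the orbit of $p$, nor its coordinates, nor $dw,dx,dv$ at $p$.
\end{lemma}

\begin{proof}
Write $H=H_{i_1}\cdots H_{i_0}$ with all factors close to the identity, where $i_0$ is so large that $F^i(p)$ is in the chart at $Q$ for $i\ge i_0$. At each $F^i(p)$, $i_0\le i\le i_1$, compose $f$ with a diffeomorphism that fixes this point and is supported in a tiny ball. Take its derivative to be $\lambda^iH_i\lambda^{-i}$ on $\K$ and the identity on the other eigenspaces. Multiplication by $\lambda$ is conformal, so these maps can be taken $C^1$ close to the identity. The formula $\beta=\lambda^{-n}\beta\circ F^n$ gives the claim.
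\end{proof}

\section{The renormalisation scheme}\label{s.ren}

In this section $f$ is prepared. Balancing the sojourn times near the two saddles is a standard device, used for instance in \cite{DP19,LT}.

\subsection{Sojourn times and the unfolding family}
Fix $\kappa\in\K^+$. There are $m_k,n_k\to\infty$ such that
\begin{equation}\label{e.sojourn}
\gamma^{m_k}\lambda^{n_k}\to\kappa,\qquad \Omega^{m_k}\to\mathrm{Id}.
\end{equation}
Indeed, write $|\kappa|=|\lambda|^t$. By (B) and Kronecker's theorem, we can choose $m_k$ so that, modulo one, $m_k\vartheta+t\to0$ and $m_k\theta_i\to0$ for $i\ge1$. If $\K=\C$ we can also require $(m_k\vartheta+t)\theta_0\to\arg\kappa/2\pi$. Let $n_k$ be the integer nearest to $m_k\vartheta+t$.

Fix a compact subset of $\cN$ and a small neighbourhood $U$ of it in $M$. For $a$ in a bounded subset of $\R^c$ let $f_{k,a}=\phi_{k,a}\circ f$. Here $\phi_{k,a}$ is obtained by cutting off, in a fixed small ball around $\widetilde X$, the translation
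\[
(w,x)\mapsto\big(w,\,x+\Gamma^{-m_k}(a,0)\big).
\]
The ball is chosen away from the rest of the orbit of $X$, the forward orbit of $U\cap\{v=0\}$ and the backward orbit of $U\cap\{w=0\}$. Then $f_{k,a}\to f$ in the $C^\infty$ topology, uniformly in $a$, and $U\cap\{v=0\}$ remains in $\Ws(Q)$.

\subsection{Convergence of the scheme}

\begin{prop}\label{p.ren}
Let $j\in\mathbb Z$. There are maps $\varepsilon_k,\varepsilon_k'$ tending to zero in the $C^1$ topology with the following properties. The solutions $(\omega,\bar\omega)\in U\times U$ of
\begin{equation}\label{e.return}
\Big(v(\omega),\ w(\bar\omega),\ y(\bar\omega)-a-L\big(\kappa\lambda^j\beta(\omega)\big)\Big)=\varepsilon_k(\omega,\bar\omega,a)
\end{equation}
form an open subset of the graph of $f_{k,a}^{\,\ell(n_k+j)+n_0+\ell m_k}$. The solutions $\bar\omega\in U$ of
\begin{equation}\label{e.wu}
\big(w(\bar\omega),\ y(\bar\omega)-a\big)=\varepsilon_k'(\bar\omega,a)
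\end{equation}
form an open subset of the unstable manifold of the orbit of $Q$ for $f_{k,a}$.
\end{prop}

\begin{proof}
Write $m=m_k$ and $n=n_k+j$. Let $\omega=(z,v)$ and $\bar\omega=(\bar w,\bar x)$, and put
\[
\tilde x=\Omega^{-m}\big(\bar x-(a,0)\big),\qquad \zeta=\big(\Lambda^nz,\ (G'')^{-m}\tilde x''\big).
\]
Both components of $\zeta$ are $O(\gamma^{-m})$ in the $C^1$ norm. By \eqref{e.trans}, the point $\omega$ goes to $\bar\omega$ by $n$ linear iterates at $Q$, the perturbed transition and $m$ linear iterates at $P$ exactly when
\[
v=B^{-n}V(\zeta),\qquad \bar w=A^mW(\zeta),\qquad \tilde x'=(G')^mh(\zeta).
\]
Such an orbit meets the support of $\phi_{k,a}$ only once. The first two right-hand sides tend to zero in $C^1$. In the third one, $\|(G')^m\|=\gamma^m$, so the nonlinear part of $h$ contributes $O(\gamma^{-m})$ in $C^1$. The linear part contributes
\[
(\gamma^{-1}G')^m\,h_1\,(\gamma^m\Lambda^nz)+(G')^mh_2(G'')^{-m}\tilde x''
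=L\big(\kappa\lambda^j\beta(z)\big)+K\tilde x''+o(1).
\]
By \eqref{e.sojourn}, $\tilde x=\bar x-(a,0)+o(1)$. This gives \eqref{e.return}. For \eqref{e.wu}, start on the branch $\{z=0\}$ of $\Wu(Q)$ through $X$ and drop the first equation.
\end{proof}

\subsection{Hyperbolic blocks}
The limit of \eqref{e.return} is not the graph of a map. We therefore use Shilnikov's cross form, through the following standard fact.

\begin{lemma}\label{l.cross}
Let $\mathbf B=\mathbf B^{\mathrm s}\times\mathbf B^{\mathrm u}$ be a product of closed balls, with the maximum norm. Let $H\colon\mathbf B\to\operatorname{int}\mathbf B$ be $C^1$ with $\|DH\|\le\theta<1$. Say that $(\xi,\eta)$ goes to $(\bar\xi,\bar\eta)$ if $(\bar\xi,\eta)=H(\xi,\bar\eta)$.

This relation has a unique fixed point. The points with an infinite forward orbit form a $C^1$ graph over $\mathbf B^{\mathrm s}$, and those with an infinite backward orbit form a $C^1$ graph over $\mathbf B^{\mathrm u}$. These orbits converge to the fixed point, and each backward step multiplies the $\eta$-distance to it by at most $\theta$. The graphs depend continuously on $H$ in the $C^1$ topology.

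If the relation is part of the graph of a diffeomorphism, the fixed point is hyperbolic of index $\dim\mathbf B^{\mathrm u}$, and the graphs are its local invariant manifolds.
\end{lemma}

\begin{proof}
A forward orbit with given $\xi_0$ is a fixed point of
\[
(\xi_{i+1},\eta_i)_{i\ge0}\mapsto\big(H(\xi_i,\eta_{i+1})\big)_{i\ge0}.
\]
This is a $C^1$ contraction with constant $\theta$ for the supremum norm. The implicit function theorem gives the first graph and its dependence on $H$. Backward orbits with given $\eta_0$ are treated in the same way. Comparison with the constant orbit gives the rate of convergence. Applying this to the derivative of $H$ at the fixed point gives the hyperbolicity.
\end{proof}

Let $p_1\in\cN$ be transverse and let $(\sigma,\tau)\in\R^{c-1}\times\R$ be coordinates of $\cN$ centred at $p_1$. We call them a \emph{$\theta$-block} for $\kappa_1\in\K^+$, where $\theta<1$, if the linear equation
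\begin{equation}\label{e.lin}
dy_{p_1}(\bar\zeta)=L\big(\kappa_1\,d\beta_{p_1}(\zeta)\big),\qquad \zeta=(\sigma,\tau),\ \bar\zeta=(\bar\sigma,\bar\tau)\in T_{p_1}\cN,
\end{equation}
is equivalent to $(\bar\sigma,\tau)=H_0(\sigma,\bar\tau)$ with $\|H_0\|<\theta$, for some norm on $\R^{c-1}$.

Given a block, extend $\sigma,\tau$ to a neighbourhood in $M$. Then $\xi=(w,\sigma)$ and $\eta=(\tau,v)$ are coordinates. Consider \eqref{e.return} with $j=0$, $\varepsilon_k=0$, $\kappa=\kappa_1$ and
\[
a=a_1:=y(p_1)-L(\kappa_1\beta(p_1)).
\]
By the implicit function theorem it can be solved for $(\bar\xi,\eta)$ near $(p_1,p_1)$. The solution has $\bar w=0$ and $v=0$, and its derivative has norm less than $\theta$ if $w$ and $v$ are given large weights.

Hence there is a box $\mathbf B$ around $p_1$ with the following property. For each $\kappa$ near $\kappa_1$, all $a$ near $a_1$ and all large $k$, equation \eqref{e.return} on $\mathbf B\times\mathbf B$ is given by a map $H_{k,a}$ as in Lemma~\ref{l.cross}. These maps converge in $C^1$, uniformly in $a$, to the map $H_{\infty,a}$ of the equation with $\varepsilon_k=0$.

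So $f_{k,a}$ has a saddle $R_{k,a}\in\mathbf B$ of index $u+1$. Its local unstable manifold is a graph over $(\tau,v)$. Therefore
\begin{equation}\label{e.arc}
\Wu_{\mathrm{loc}}(R_{k,a})\pitchfork\{v=0\}\ \text{ is an arc of $\Ws(Q)$ parametrised by $\tau$.}
\end{equation}

\section{Creation of cycles of coindex one}\label{s.crit}

For a regular point $p$ and $\kappa\in\K^+$, consider the endomorphism of $\R^c$
\[
D(p,\kappa)=L\circ\kappa\,d\beta_p\circ(dy_p)^{-1}.
\]

\begin{prop}\label{p.crit}
Let $f$ be prepared, $p$ regular and $\kappa\in\K^+$. Assume that $D=D(p,\kappa)$ has a simple eigenvalue $\mu$ with $|\mu|>1$, and that its other eigenvalues have modulus less than one. Assume also one of the following:
\begin{itemize}
\item[(I)] $L(\kappa\beta(p))=0$;
\item[(II)] there are a regular point $q$ and $j\in\mathbb Z$ such that
\[
y(p)-y(q)=L(\kappa\beta(p))=L(\kappa\lambda^j\beta(q)),\qquad \|D(q,\kappa\lambda^j)\|\le\tfrac12 .
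\]
\end{itemize}
Then there are $a_k\to a_0:=y(p)-L(\kappa\beta(p))$ such that, for large $k$, the map $f_{k,a_k}$ has a coindex one cycle between $Q$ and a saddle $R_{k,a_k}\to p$, and $Q$ has a transverse homoclinic point.
\end{prop}

\begin{proof}
The components of $y-y(p)$ in the stable and unstable spaces of $D$ form a block at $p$. This gives the saddles $R_{k,a}$. By \eqref{e.arc}, their unstable manifolds meet $\Ws(Q)$.

\emph{A disc in the unstable manifold of $Q$.} In case (I), put $\Phi(a)=a$ and $D'=0$. In case (II) we have $a_0=y(q)$. Let $q_a\in\cN$ be the point near $q$ with $y(q_a)=a$, and put
\[
\Phi(a)=a+L(\kappa\lambda^j\beta(q_a)),\qquad D'=D(q,\kappa\lambda^j).
\]
In both cases $\Phi(a_0)=y(p)$ and $\Phi'(a_0)=\mathrm{Id}+D'$.

For $a$ near $a_0$, the unstable manifold of the orbit of $Q$ contains a disc $\Delta_{k,a}$ near $p$ that is a graph over $v$ and converges in $C^1$ to $\{w=0,\ y=\Phi(a)\}$. In case (I) this is \eqref{e.wu}. In case (II), impose \eqref{e.wu} on a point $\omega$ near $q$ and \eqref{e.return} on $(\omega,\bar\omega)$, with $\bar\omega$ near $p$. Since $(w,y,v)$ are coordinates at both $q$ and $p$, the implicit function theorem determines $\omega$ and $\bar\omega$ in terms of $v(\bar\omega)$ and $a$. The point of $\Delta_{k,a}$ with $v=0$ is a transverse homoclinic point of $Q$.

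\emph{Choice of the parameter.} Write $\Ws_{\mathrm{loc}}(R_{k,a})$ as
\[
\tau=\tau_{k,a}(w,\sigma),\qquad v=v_{k,a}(w,\sigma).
\]
We have $v_{\infty,a}=0$, so $v_{k,a}\to0$ in $C^1$. Thus exactly one point of $\Delta_{k,a}$ satisfies the second equation. Let $\chi_k(a)$ be the value of $\tau-\tau_{k,a}(w,\sigma)$ at that point. The functions $\chi_k$ are continuous and converge uniformly to the function $\chi_\infty$ defined in the same way. A zero of $\chi_k$ gives the required cycle.

Let $y_a$ be the $y$-coordinate of the fixed point of the limit relation. It equals $y(p)$ at $a_0$, with derivative $(\mathrm{Id}-D)^{-1}$. Let $\varphi\ne0$ be a linear form with $\varphi\circ D=\mu\varphi$. In the coordinate $y$, the limit stable graph cuts $\cN$ in a hypersurface through $y_a$. This hypersurface depends $C^1$ continuously on $a$ and is tangent to $\ker\varphi$ when $a=a_0$. So, for a constant $C\ne0$,
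\[
\chi_\infty(a)=C\,\varphi\big(\Phi(a)-y_a\big)+o(|a-a_0|).
\]
The derivative of $\varphi(\Phi(a)-y_a)$ at $a_0$ is
\[
\varphi\circ\big(\mathrm{Id}+D'-(\mathrm{Id}-D)^{-1}\big)=\varphi\circ D'+\frac{\mu}{\mu-1}\,\varphi .
\]
It is nonzero, because $\|D'\|\le\frac12<|\mu/(\mu-1)|$. Hence $\chi_\infty$ changes sign at $a_0$ along some line. The intermediate value theorem gives zeros $a_k\to a_0$ of $\chi_k$.
\end{proof}

Our first application includes cycles in which the strong stable manifold takes part. The relevance of such intersections in coindex two was pointed out in \cite{BDKLP}.

\begin{coro}\label{c.strong}
Let $f$ be prepared. Suppose that $\Wu(P)$ meets $\Wss(Q)$, or that $L$ is not injective. Then $f$ is a $C^\infty$ limit of diffeomorphisms for which $Q$ belongs to a basic set having a $C^1$ robust cycle of coindex one.
\end{coro}

\begin{proof}
By Theorem~\ref{t.LT}, it suffices to arrange case (I) of Proposition~\ref{p.crit}.

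Suppose that $L$ has rank one. Either hypothesis gives $p\in\cN$ and $\kappa\in\K^+$ with $L(\kappa\beta(p))=0$. By Lemma~\ref{l.jet} we may assume that $p$ is regular and that $D(p,\kappa)$, which has rank at most one, has nonzero trace. Now multiply $\kappa$ by a large positive number.

Suppose that $L$ has rank two. Then $\K=\C$ and $\beta(p)=0$ for some $p\in\cN$. We may assume that $p$ is regular and that $J=d\beta_p\circ(dy_p)^{-1}\circ L$ has singular values $s_1>s_2>0$. By the singular value decomposition, some $e^{i\alpha}J$ is symmetric, with eigenvalues of moduli $s_1$ and $s_2$. The nonzero eigenvalues of $D(p,\kappa)$ are those of $\kappa J$. Take $\kappa=e^{i\alpha}(s_1s_2)^{-1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}: robust cycles}\label{s.cycles}

Passing to $f^{-1}$ exchanges the roles of the saddles, so we take $S=Q$. By Lemma~\ref{l.prep}, we may assume that $f$ is prepared and has a tangency $Y\in\cN$.

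Let $I$ be the image of $L$, let $\rho=\dim I$, and put $b=L\circ\beta$. If $\rho=1$, identify $I$ with $\R$ and use only real $\kappa>0$. If $\rho=2$, identify $I$ with $\C$ through $L$. In both cases $L(\kappa\beta)=\kappa b$.

\subsection{A generic tangency}
After a linear change in $\R^u$ we have $v=(v_1,v')\in\R\times\R^{u-1}$, where $dv_1$ vanishes on $T_Y\Wu(P)$. Keeping this property, we use Lemma~\ref{l.jet} to obtain the conditions (T1)--(T4) below.

\smallskip\noindent(T1) \emph{At $Y$, the differential $dv'$ has rank $u-1$ on $\ker(dw,dy)$.}

Then, near $Y$, the set $\mathcal Z=\{w=0,\ v'=0\}$ is a manifold of dimension $c+1$ on which $y$ is a submersion, and $\cN=\mathcal Z\cap\{v_1=0\}$. The submanifold
\[
\mathcal Z_0=\mathcal Z\cap\{y-y(Y)\in I\}
\]
has dimension $\rho+1$. Let $e$ be a nonvanishing vector field on $\mathcal Z$ spanning $\ker dy$. It is tangent to $\mathcal Z_0$.

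\smallskip\noindent(T2) \emph{We have $b(Y)\ne0$, and $db\colon T_Y\mathcal Z_0\to I$ is onto, with kernel spanned by a vector $e'$ not parallel to $e$.}

\smallskip\noindent(T3) \emph{For the Hessian $\fq$ of $v_1|_{\mathcal Z}$ at $Y$, the numbers $\fq(e,e)$, $\fq(e,e')$, $\fq(e',e')$ and $\fq(e,e)\fq(e',e')-\fq(e,e')^2$ are nonzero.}

\smallskip
Define
\[
\hat p=\pm\Big(e'-\frac{\fq(e,e')}{\fq(e,e)}\,e\Big),\qquad
\hat t=-\frac{2\fq(\hat p,e')}{\fq(e',e')},\qquad
\hat q=\hat p+\hat te',\qquad
\hat\kappa=-\frac{\hat t\,dy(e')}{b(Y)} .
\]
Then
\begin{equation}\label{e.q}
\fq(\hat p,e)=0,\qquad \fq(\hat p,e')\ne0,\qquad \fq(\hat q,e)\ne0,\qquad\hat\kappa\ne0.
\end{equation}
If $\rho=1$, choose the sign of $\hat p$ so that $\hat\kappa>0$. Let $\hat T\subset T_Y\mathcal Z$ be the kernel of $\fq(\hat p,\cdot)$. By \eqref{e.q}, $dy(\hat T)$ is a hyperplane of $\R^c$ that does not contain $dy(e')\in I$.

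\smallskip\noindent(T4) \emph{The vector $\hat\kappa\,db(e)$ is not in $dy(\hat T)$.}

This vector is a nonzero element of $I$, so (T4) is automatic if $\rho=1$. If $\rho=2$, it holds after a small change of the argument of $b(Y)$.

\subsection{Unfolding the tangency}
Consider the function $\tau=dv_1(e)$ on $\mathcal Z$. Its differential at $Y$ is $\fq(e,\cdot)$. The forms $dw,dy,dv'$ are independent and their common kernel is spanned by $e$. Hence, on $\mathcal Z$,
\begin{equation}\label{e.det}
\det(dw,dy,dv)=\tau\cdot(\text{a nonvanishing function}).
\end{equation}

For small $\delta>0$ choose a point
\[
p_1=Y+\delta\hat p+O(\delta^2)\in\mathcal Z_0\cap\{\tau=0\}.
\]
Using Lemma~\ref{l.jet}, subtract from $v_1$ the constant $v_1(p_1)=O(\delta^2)$. Now $p_1\in\cN$.

The curve in $\mathcal Z_0$ through $p_1$ on which $b$ is constant has the form $p_1+\delta te'+O(\delta^2)$, for bounded $t$. Along it, $\delta^{-2}v_1$ converges in $C^1$ to
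\[
\fq(\hat p,e')\,t+\tfrac12\fq(e',e')\,t^2 .
\]
This polynomial has a simple zero at $\hat t$. So there is a point
\[
q_1=Y+\delta\hat q+o(\delta)\in\cN\cap\mathcal Z_0\qquad\text{with}\qquad b(q_1)=b(p_1),
\]
and $b|_{\cN\cap\mathcal Z_0}$ is a local diffeomorphism at $q_1$. Put
\[
\kappa_1=\frac{y(p_1)-y(q_1)}{b(p_1)}=\delta\hat\kappa+o(\delta).
\]

At $p_1$ and $q_1$ the forms $\delta^{-1}dv_1|_{\mathcal Z}$ converge to $\fq(\hat p,\cdot)$ and $\fq(\hat q,\cdot)$. Therefore $p_1$ is transverse and $T_{p_1}\cN\to\hat T$. By \eqref{e.q}, the point $q_1$ is regular and $(dy_{q_1})^{-1}$ stays bounded. Thus $\|D(q_1,\kappa_1)\|=O(\delta)$.

We now construct a block at $p_1$. Since $\tau(p_1)=0$, the vector $e$ lies in $T_{p_1}\cN$ and spans the kernel of $dy_{p_1}$. Let $\varpi$ be the projection of $\R^c$ onto $dy(T_{p_1}\cN)$ along $\kappa_1db(e)$. By (T4), it is well defined and bounded as $\delta\to0$. With $\sigma=\varpi(y-y(p_1))$, the pair $(\sigma,\tau)$ is a coordinate system of $\cN$ at $p_1$. Equation \eqref{e.lin} splits as
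\[
\bar\sigma=\varpi\big(\kappa_1db(\zeta)\big),\qquad 0=(\mathrm{Id}-\varpi)\big(\kappa_1db(\zeta)\big).
\]
The first right-hand side vanishes on $e$. So it is a linear function of $\sigma$ alone, of norm $O(\delta)$. The second does not vanish on $e$, so the second equation expresses $\tau$ as a linear function of $\sigma$.

Fix $\delta$ small and multiply $\tau$ by a small constant. We get a $\frac14$-block for $\kappa_1$, with box $\mathbf B$, and $\|D(q_1,\kappa_1)\|<\frac12$.

\subsection{The cycle of coindex one}\label{ss.cycle}
The vector $e$ is tangent to $\cN\cap\mathcal Z_0$ at $p_1$, and $d\tau(e)\ne0$. So there are points $p\in\cN\cap\mathcal Z_0$ arbitrarily close to $p_1$ with $\tau_*:=\tau(p)\ne0$. They are regular by \eqref{e.det}. Take such a point, take $q\in\cN\cap\mathcal Z_0$ near $q_1$ with $b(q)=b(p)$, and put
\[
\kappa=\frac{y(p)-y(q)}{b(p)},\qquad a_0=y(q).
\]
If $p$ is close enough to $p_1$, condition (II) holds with $j=0$. Moreover, $p$ is then the fixed point of the limit relation in $\mathbf B$ with parameters $(\kappa,a_0)$.

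In the coordinate $y$, the linearisation of this relation on $T_p\cN$ is the graph of $D(p,\kappa)$. Its cross form has norm at most $\frac14$. By Lemma~\ref{l.cross}, it has a contracted invariant hyperplane and an expanded invariant line. So $D(p,\kappa)$ satisfies the spectral hypothesis of Proposition~\ref{p.crit}.

That proposition gives maps $f_k=f_{k,a_k}\to f$ with a coindex one cycle between $Q$ and $R_k=R_{k,a_k}$, and with a transverse homoclinic point of $Q$. Theorem~\ref{t.LT}, applied to $f_k$, proves item (i).

\section{Proof of Theorem~\ref{t.main}: homoclinic tangencies}\label{s.tang}

\subsection{Folds generate tangencies}

\begin{lemma}\label{l.fold}
Let $f$ be prepared. Suppose that $(p_t)_{t\in[0,1]}$ is a path of transverse points of $\cN$, and that the Jacobian of $(w,y,v)$ with respect to $(w,x)$ has opposite signs at its endpoints. Then $f$ is a $C^\infty$ limit of diffeomorphisms with a homoclinic tangency associated to $Q$.
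\end{lemma}

\begin{proof}
Choose a continuous family of small discs through the points $p_t$, transverse to $\cN$, on which $(w,v)$ are coordinates. Consider \eqref{e.wu} together with $v(\bar\omega)=0$, where the unknowns are $a$ and a point $\bar\omega$ of the disc through $p_t$. For large $k$ there is a unique solution near $a=y(p_t)$, $\bar\omega=p_t$, and it is continuous in $t$. The point $\bar\omega$ is a homoclinic point of $Q$ for $f_{k,a}$.

This homoclinic point is transverse exactly when the Jacobian of $\big((w,y)-\varepsilon_k'(\cdot,a),\,v\big)$ does not vanish there. For large $k$ that Jacobian has opposite signs at $t=0$ and $t=1$. So it vanishes for some $t$.
\end{proof}

Let $R$ be a saddle of index $u+1$ with exactly one unstable multiplier of smallest modulus. Then $\Wu(R)$ carries a strong unstable bundle $\Euu$ of dimension $u$. Along an arc of $\Wu(R)\pitchfork\Ws(Q)$, orient continuously $\Euu$ and the normal bundle of $\Ws(Q)$. We say that $(R,Q)$ is \emph{folded} if, for some such arc, the projection from the first bundle to the second has determinants of opposite signs at the endpoints. Compact parts of the invariant manifolds and of $\Euu$ vary continuously with the diffeomorphism, so this is an open condition.

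\begin{lemma}\label{l.folded}
If $p$ is close enough to $p_1$ and $k$ is large, the pair $(R_k,Q)$ of Section~\ref{ss.cycle} is folded.
\end{lemma}

\begin{proof}
Since $R_k\to p$, the saddle $R_k$ is the fixed point of the return map in the box $\mathbf B$ at $p_1$. Let $\mathcal A_k$ be the part of the arc \eqref{e.arc} where $|\tau-\tau_*|\le2|\tau_*|$. Its endpoints converge to points of $\cN$ with $\tau=-\tau_*$ and $\tau=3\tau_*$.

By Lemma~\ref{l.cross} with $\theta=\frac14$, all strictly backward iterates of $\mathcal A_k$ by the return map satisfy $|\tau|\ge|\tau_*|/3$ for large $k$. By \eqref{e.return}, $w$ and $v$ tend to zero uniformly on them. So, by \eqref{e.det}, these iterates lie in a compact set $\mathcal K$, independent of $k$, on which $(dw,dy,dv)$ is invertible.

Consider the cones $\mathcal C_\alpha=\{|(dw,dy)|\le\alpha|dx''|\}$. Fix $\alpha$ so small that $|\zeta|\le C|dv(\zeta)|$ for all $\zeta\in\mathcal C_\alpha$ based in $\mathcal K$. Let $\bar\zeta$ be the image of such a vector by the return map. Differentiating \eqref{e.return} gives
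\[
|dv(\zeta)|+|dw(\bar\zeta)|+|dy(\bar\zeta)-\kappa\,db(\zeta)|\le o(1)\,(|\zeta|+|\bar\zeta|).
\]
The first term gives $|\zeta|\le o(1)|\bar\zeta|$. The other two then give $\bar\zeta\in\mathcal C_{\alpha_k}$, with $\alpha_k\to0$.

At $R_k$ the cone $\mathcal C_\alpha$ is thus strictly invariant and expanded. It therefore contains an invariant subspace of dimension $u$ whose multipliers are larger in modulus than all the others. So $\Euu$ is defined. It lies in $\mathcal C_\alpha$ near $R_k$ and, by iteration, in $\mathcal C_{\alpha_k}$ along $\mathcal A_k$.

Orient $\Euu$ by $dx''$. At the endpoints of $\mathcal A_k$, the determinant of $dv|_{\Euu}$ converges to that of $dv|_{\ker(dw,dy)}$. By \eqref{e.det}, the two limits are nonzero and have opposite signs.
\end{proof}

\subsection{End of the proof}
Fix a large $k$ and write $R=R_k$. By Theorem~\ref{t.LT} and Lemma~\ref{l.folded}, arbitrarily close to $f_k$ there is a nonempty open set $\mathcal U\subset\mathrm{Diff}^\infty(M)$ in which $(R,Q)$ is folded and basic sets $\Sigma\ni Q$ and $\Upsilon\ni R$ have a $C^1$ robust cycle.

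The invariant manifolds of the orbits of $Q$ and $R$ are dense in those of $\Sigma$ and $\Upsilon$. So a local translation at a point of $\Wu(\Sigma)\cap\Ws(\Upsilon)$ gives a map in $\mathcal U$ with a cycle between $R$ and $Q$. By Lemma~\ref{l.prep} we may take it prepared, with $R$ in the role of $P$.

For this cycle $c=1$ and $g_1<g_2$. Hence $K=0$ and $\ker(dw,dy)=\Euu$ on $\Wu(R)$. Being folded is then exactly the hypothesis of Lemma~\ref{l.fold}. We obtain a map in $\mathcal U$ with a homoclinic tangency associated to $Q$. Theorem~\ref{t.N} now gives $g\in\mathcal U$ satisfying (ii). As every map in $\mathcal U$ satisfies (i), the proof is complete.\qed

\section{Proof of Theorem~\ref{t.all}: cycles without tangencies}\label{s.all}

The case $c=1$ is \cite{BD08}, so let $c\ge2$. We may assume that $f$ is prepared and that $\cN$ has a regular point. By Theorem~\ref{t.main} and Corollary~\ref{c.strong}, we may also assume that all points of $\cN$ are transverse, that $\beta$ has no zero on $\cN$, and that $L$ is injective. Thus $\cN$ is a manifold without boundary, and the image $I$ of $L$ has the dimension of $\K$.

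Whenever the hypotheses of Proposition~\ref{p.crit} are met, Theorem~\ref{t.LT} finishes the proof.

\subsection{The case $g_1<g_c$}
The image of the map $\cN\to\R^c/I$ induced by $y$ has nonempty interior. By Sard's theorem, some fibre $\mathcal S$ of this map is a nonempty manifold without boundary, of the same dimension as $\K$. It is closed in $\cN$. We distinguish two cases.

\smallskip\noindent\emph{The map $\beta\colon\mathcal S\to\K$ is proper.} If it were injective, its image would be open, by invariance of domain, and also closed. It would then contain $0$, which we have excluded. So there are $p\ne q$ in $\mathcal S$ with $\beta(p)=\beta(q)$.

These points lie on different orbits. Indeed, $q=f^i(p)$ implies $f^i(Q)=Q$ and $|\beta(q)|=|\lambda|^{i/\ell}|\beta(p)|$, so that $i=0$.

By Lemma~\ref{l.jet}, keeping the values of $\beta$, we may assume that $p$ and $q$ are regular and that $y(p)-y(q)\in I\setminus\{0\}$. We may also assume that the maps $J_p=d\beta_p\circ(dy_p)^{-1}\circ L$ and $J_q$ are invertible. Put
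\[
\kappa=\frac{L^{-1}\big(y(p)-y(q)\big)}{\beta(p)} .
\]
Exchanging $p$ and $q$ if necessary, we have $\kappa\in\K^+$.

Apply Lemma~\ref{l.franks} at $p$ to turn $\kappa J_p$ into $\pm2$ if $\K=\R$, and into $\operatorname{diag}(2,\pm\frac12)$ if $\K=\C$. The eigenvalues of $\kappa J_p$ are the nonzero eigenvalues of $D(p,\kappa)$. Apply the same lemma at $q$, with a small positive multiple of the identity, to get $\|D(q,\kappa)\|\le\frac12$. Case (II) of Proposition~\ref{p.crit} now holds with $j=0$.

\smallskip\noindent\emph{The map $\beta\colon\mathcal S\to\K$ is not proper.} Then there are $p_n\in\mathcal S$ such that $\beta(p_n)$ is bounded, while $|z(p_n)|\to\infty$ or $|x(p_n)|\to\infty$.

Suppose that $|z(p_n)|\to\infty$. Along a subsequence, there are $i_n\to\infty$ such that $\Lambda^{i_n}z(p_n)$ converges to a nonzero vector. Since $\lambda^{i_n}\beta(p_n)\to0$, the points $F^{i_n}(p_n)\in\Wu(P)$ converge to a point $Z\in\Wss(Q)\setminus\{Q\}$.

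Apply Theorem~\ref{t.H} at $Z$. Take the tube away from the closure of the orbit of $X$, the forward orbit of $f(Z)$, and a small local unstable manifold of the orbit of $P$. Take $Z_1$ in this local manifold and $Z_2=f(Z)$. The resulting $C^1$ perturbation keeps the orbit of $X$ and the dynamics near the saddles. For it, the unstable manifold of the orbit of $P$ meets $\Wss(Q)$. We conclude by Lemma~\ref{l.prep} and Corollary~\ref{c.strong}.

Suppose that $|x(p_n)|\to\infty$. Both $K$ and $L$ take values in $E$, and $g_1<g_c$. Hence the coordinates $x_i$ with $g_i=g_1$ are constant on $\mathcal S$. These coordinates play the role of $\beta$ for $f^{-1}$, so the previous argument applies to $f^{-1}$.

\subsection{The case $g_1=g_c$}
By (A), we have $c=2$ and the weakest unstable multipliers of $P$ are nonreal.

Suppose that $\K=\R$. After preparing $f^{-1}$, the map $L$ of $f^{-1}$ goes from $\C$ to a line. So Corollary~\ref{c.strong} applies to $f^{-1}$.

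Suppose that $\K=\C$. As $g_2<g_3$, we have $K=0$ and $y\circ F=\Gamma'y$, where $\Gamma'$ is $\gamma$ times a rotation. After a perturbation, there is a regular point $p$ with $y(p)\ne0$ and $d\beta_p$ invertible. Choose $i$ with $\gamma^i\ge4$, and put
\[
q=F^i(p),\qquad\kappa=\frac{L^{-1}\big(y(p)-y(q)\big)}{\beta(p)}\ne0 .
\]
By Lemma~\ref{l.franks}, we may assume that $D(p,\kappa)=\operatorname{diag}(2,\pm\frac12)$. Then $\lambda^{-i}\beta(q)=\beta(p)$, and
\[
D(q,\kappa\lambda^{-i})=D(p,\kappa)\,(\Gamma')^{-i}
\]
has norm at most $\frac12$. So case (II) holds with $j=-i$. This completes the proof.\qed

\section{Proof of Theorem~\ref{t.fragile}: a fragile nontransverse cycle}\label{s.fragile}

\subsection{The diffeomorphism}
Let $\mathbf n,\mathbf s$ be the poles of $\mathbb S^{d-1}\subset\R^d$. Near them we use the coordinates $x=(x_1,\dots,x_{d-1})$. Put $\Gamma=\operatorname{diag}(2,3,\dots,3)$. Let $\psi$ be a diffeomorphism of the sphere that equals $\Gamma$ near $\mathbf n$ and $\Gamma^{-1}$ near $\mathbf s$, preserves the sign of $x_1$, and whose other orbits go from $\mathbf n$ to $\mathbf s$. To get it, glue the two linear vector fields to the meridian field by a partition of unity and take the time-one map.

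On $\mathbb S^1=\R/2\mathbb Z$ take an orientation preserving diffeomorphism $\phi$ whose only periodic points are a hyperbolic source $0$ and a hyperbolic sink $1$. Let $J\subset(0,1)$ be a compact interval disjoint from its iterates. Let $\varrho_t$ be the rotation of the $(x_2,x_d)$-plane by an angle that grows from $0$ to $2\pi$ as $t$ crosses $J$, with $\varrho_t=\mathrm{id}$ for $t\notin J$. We ask that the angle equals $\pi$ only at one point $t_0$, where its derivative is nonzero.

Finally, let $\chi\colon\mathbb S^{d-1}\to[0,1]$ be a bump function with $\chi(\xi_0)=1$ at some point $\xi_0$. Take its support in $\{x_1>0\}$ and disjoint from its $\psi$-iterates. Define
\[
f=\Theta_2\circ\Theta_1\circ(\phi\times\psi),\qquad
\Theta_1(t,\xi)=(t,\varrho_t\xi),\qquad
\Theta_2(t,\xi)=(t+\chi(\xi),\xi).
\]

This map has a sink $(1,\mathbf s)$, a source $(0,\mathbf n)$, and saddles $P=(1,\mathbf n)$ and $Q=(0,\mathbf s)$ of indices $d-1$ and $1$. Near $(0,\xi_0)$, the manifold $\Wu(P)$ contains $\{t=1+\chi(\xi)\}$ and $\Ws(Q)$ contains $\{t=2\}$. This is a heterodimensional tangency.

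The arcs
\[
\alpha^{\mathrm u}\colon t\mapsto(t,\varrho_t\mathbf s),\qquad\alpha^{\mathrm s}\colon t\mapsto(t,\mathbf n),\qquad t\text{ near }t_0,
\]
lie in $\Wu(Q)$ and $\Ws(P)$ respectively, and they meet at $X=(t_0,\mathbf n)$. Their tangent lines at $X$ are different and are contained in $\{dx_1=0\}$.

The following properties are immediate from the construction.
\begin{itemize}
\item[(a)] The points of $\Wu(Q)\setminus\{Q\}$ outside the orbit of $X$ are in the basin of the sink. So are the points $(1,\xi)\ne P$ with $x_1(\xi)\le0$.
\item[(b)] The points of $\Ws(P)\setminus\{P\}$ outside the orbit of $X$ are in the basin of the source. So are the points $(0,\xi)\ne Q$ with $x_1(\xi)\le0$.
\item[(c)] Along the orbit of $X$, the derivative of $f$ preserves the ray of $e_1=\partial/\partial x_1$.
\end{itemize}

\subsection{The cycle cannot be stabilised}
Suppose that it can. By the Kupka--Smale theorem, there are $g_n\to f$ in the $C^1$ topology with $\Wu(Q)\cap\Ws(P)=\emptyset$ and with a cycle between transitive hyperbolic sets $\Sigma_n\ni Q$ and $\Upsilon_n\ni P$. Let $\alpha_n^{\mathrm u},\alpha_n^{\mathrm s}$ be the continuations of the two arcs.

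For $g_n$, the set $\Wu(Q)\setminus\{Q\}$ has a point outside the basin of the sink. Indeed, it meets $\Ws(\Upsilon_n)$ if $\Sigma_n=\{Q\}$, and it meets $\Sigma_n$ otherwise. Limits of points outside the basins for $g_n$ are outside the basin for $f$. By (a), after iterating, we get points $a_n\in\alpha_n^{\mathrm u}$ outside the basin with $a_n\to X$.

We claim that there are $b_n\in\alpha_n^{\mathrm s}$ with $b_n\to X$ such that the direction of $a_n-b_n$ tends to $e_1$.

A fixed number of iterates takes $a_n$ to a neighbourhood of $P$ on which $f=\phi\times\Gamma$. There we straighten $\Ws_{\mathrm{loc}}(P)$ by a change $x\mapsto x-s_n(t)$, with $s_n\to0$ in $C^1$. Then $g_n$ acts on $x$ by $x\mapsto\Gamma_n(t,x)x$, where the matrices $\Gamma_n(t,x)$ converge uniformly to $\Gamma$.

The $x$-coordinate of our point is nonzero and tends to zero. So the first time at which $|x|$ exceeds a small fixed constant tends to infinity. Every limit of the points reached at that time has the form $(1,\xi)\ne P$ and is outside the basin. By (a), it has $x_1(\xi)>0$. Under $\Gamma^{-1}$, the ray of $e_1$ attracts all rays in $\{x_1>0\}$, uniformly on compact sets. Since $\Gamma_n\to\Gamma$, the direction of the initial $x$-coordinate tends to $e_1$.

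Take the point with the same $t$ and with $x=0$, and pull it back to a point $b_n$ near $X$. The claim follows from (c).

The same argument for $g_n^{-1}$, using (b), gives $b_n'\in\alpha_n^{\mathrm s}$ and $a_n'\in\alpha_n^{\mathrm u}$ tending to $X$ such that the direction of $b_n'-a_n'$ tends to $e_1$. Therefore the vector
\[
(a_n-b_n)+(b_n'-a_n')=(a_n-a_n')+(b_n'-b_n)
\]
is nonzero and its direction tends to $e_1$. The right-hand side is the sum of a chord of $\alpha_n^{\mathrm u}$ and a chord of $\alpha_n^{\mathrm s}$. The two tangent lines at $X$ are different, so every limit direction of this sum lies in the plane they span. That plane is contained in $\{dx_1=0\}$, a contradiction.\qed

\begin{thebibliography}{99}

\bibitem{BDKLP} P.~G. Barrientos, L.~J. D\'iaz, Y.~Ki, C.~Lizana and S.~A. P\'erez, \emph{Robust heterodimensional cycles of co-index two via split blending machines}, arXiv:2511.12412.

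\bibitem{BP} P.~G. Barrientos and S.~A. P\'erez, \emph{Robust heteroclinic tangencies}, arXiv:1903.00264.

\bibitem{Bo} C.~Bonatti, \emph{Towards a global view of dynamical systems, for the $C^1$-topology}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{BD08} C.~Bonatti and L.~J. D\'iaz, \emph{Robust heterodimensional cycles and $C^1$-generic dynamics}, J. Inst. Math. Jussieu 7 (2008).

\bibitem{BD12} C.~Bonatti and L.~J. D\'iaz, \emph{Fragile cycles}, J. Differential Equations 252 (2012); arXiv:1103.3255.

\bibitem{BDK} C.~Bonatti, L.~J. D\'iaz and S.~Kiriki, \emph{Stabilization of heterodimensional cycles}, Nonlinearity 25 (2012); arXiv:1104.0980.

\bibitem{DP19} L.~J. D\'iaz and S.~A. P\'erez, \emph{H\'enon-like families and blender-horseshoes at non-transverse heterodimensional cycles}, arXiv:1806.06409.

\bibitem{DP} L.~J. D\'iaz and S.~A. P\'erez, \emph{Nontransverse heterodimensional cycles: stabilisation and robust tangencies}, arXiv:2011.08926.

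\bibitem{Fr} J.~Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. 158 (1971).

\bibitem{GTS} S.~V. Gonchenko, D.~V. Turaev and L.~P. Shilnikov, \emph{On the existence of Newhouse regions in a neighborhood of systems with a structurally unstable homoclinic Poincar\'e curve (the multidimensional case)}, Russian Acad. Sci. Dokl. Math. 47 (1993).

\bibitem{Ha} S.~Hayashi, \emph{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. 145 (1997).

\bibitem{Li} D.~Li, \emph{$C^1$-robust homoclinic tangencies}, arXiv:2406.12500.

\bibitem{LT} D.~Li and D.~Turaev, \emph{Persistence of heterodimensional cycles}, Invent. Math. 236 (2024); arXiv:2105.03739.

\bibitem{Ne} S.~Newhouse, \emph{The abundance of wild hyperbolic sets and nonsmooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979).

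\bibitem{Pa} J.~Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

\bibitem{PV} J.~Palis and M.~Viana, \emph{High dimension diffeomorphisms displaying infinitely many periodic attractors}, Ann. of Math. 140 (1994).

\bibitem{Ro} N.~Romero, \emph{Persistence of homoclinic tangencies in higher dimensions}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{WX} L.~Wen and Z.~Xia, \emph{$C^1$ connecting lemmas}, Trans. Amer. Math. Soc. 352 (2000).

\end{thebibliography}

\end{document}
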